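\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gnp}{\mathcal{G}(n,p)}
\newcommand{\mc}{\mathcal}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{The mixing threshold for colourings of dense random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Glauber dynamics moves between the proper $k$-colourings of a graph by recolouring one vertex at a time. For the dense random graph $G\sim\Gnp$ with $p$ constant, earlier results give rapid mixing only when $k$ is of order at least $n$, whereas the chromatic number has order $n/\log n$. We show that the dynamics has a sharp threshold at $(2+o(1))\chi(G)$ colours, and locate the corresponding colouring rate $n/k$ to within $O(\log\log n)$. Above the threshold, the dynamics mixes in polynomial time from every initial colouring, and its relaxation time is $(1+o(1))n$, as on the graph with no edges. For every $k\ge\chi(G)$ below the threshold, it is not irreducible. Consequently, the colourings of almost every graph can be sampled and approximately counted in polynomial time with asymptotically as few colours as the greedy algorithm uses to find one.
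\end{abstract}

\section{Introduction and results}

Let $G\sim\Gnp$ be the random graph on $n$ labelled vertices in which edges appear independently with a constant probability $p\in(0,1)$, and write $q=1-p$ and $b=1/q$. A statement holds \emph{with high probability} (whp) if its probability tends to $1$ as $n\to\infty$. All colourings in this paper are proper.

Grimmett and McDiarmid \cite{GM} showed in 1975 that the greedy algorithm whp colours $G$ with $(1+o(1))n/\log_b n$ colours. Bollob\'as \cite{Bol} proved that half as many suffice, that is,
\[
\chi(G)=(1+o(1))\frac{n}{2\log_b n}\quad\text{whp.}
\]
Heckel \cite{Hec} determined the \emph{colouring rate} $n/\chi(G)$ up to an error of $o(1)$, and finer results have followed \cite{HP,HR}. None of this work says how to find a colouring. No polynomial-time algorithm is known to beat the greedy algorithm by a constant factor, a problem which goes back to Karp \cite{Karp}. The usual explanation is that the set of $k$-colourings changes its structure at about $2\chi(G)$ colours: with more colours it should be easy to explore by local moves, and with fewer it should fall apart. We prove a precise form of this statement.

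One step of the (heat-bath) \emph{Glauber dynamics} chooses a vertex $v$ uniformly at random and gives it a uniformly random colour among those not used on its neighbours. The uniform distribution on $k$-colourings is stationary. The \emph{relaxation time} $\trel$ is the inverse of the spectral gap of this Markov chain. For the graph with no edges, $\trel=n$.

Jerrum \cite{Jer} proved rapid mixing on graphs of maximum degree $\Delta$ for $k>2\Delta$. A long sequence of improvements has recently reached optimal mixing for $k\ge(1+\delta)\Delta$ and large $\Delta$ \cite{Opt}, and polynomial mixing for $k\ge\Delta+2$ \cite{Two}. For $\Gnp$, these results require $k\ge(p+o(1))n$, and we know of no earlier rapid mixing result with $k=o(n)$.

More is known about the sparse random graph $\mc G(n,d/n)$, where $d$ is a large constant and the greedy algorithm uses about $d/\log d$ colours. With fewer colours, typical colourings are shattered and frozen \cite{AC,Mol}. With more, the dynamics is irreducible \cite{AF}. Rapid mixing has been established for $k\ge(1+o(1))d$ by Li and Yang \cite{LY} and by Schiller \cite{Sch}. The result closest to ours is due to Galanis and Zhang \cite{GZ}, who sample colourings of $\mc G(n,d/n)$ for $k\ge d/\log d$ by inserting edges one at a time; see also \cite{Ann} for random regular graphs and \cite{SZ} for the Glauber dynamics on trees. Their method relies on the graph being locally tree-like, and does not analyse the Glauber dynamics.

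Our main theorem determines the behaviour of the dynamics on dense random graphs for all $k$ outside a narrow window.

\begin{theorem}\label{main}
Let $p\in(0,1)$ be constant and $G\sim\Gnp$. There is a constant $C=C(p)$ such that whp the following statements hold simultaneously for all $k\ge\chi(G)$.
\begin{enumerate}[a)]
\item If $n/k\le\log_b n-22\log_b\log n$, then the Glauber dynamics on the $k$-colourings of $G$ is irreducible, and
\[
n\le\trel\le\Big(1+\frac{C}{\log^2 n}\Big)n.
\]
\item If $n/k\ge\log_b n+C$, then it is not irreducible.
\end{enumerate}
\end{theorem}

So the relaxation time jumps from $(1+o(1))n$ to infinity at $k=(2+o(1))\chi(G)$. Part~a) also says that a uniformly random colouring satisfies the Efron--Stein inequality
\begin{equation}\label{ES}
\Var h\le\big(1+O(\log^{-2}n)\big)\sum_v\E\Var_v h
\end{equation}
for every function $h$, where $\Var_v$ is the variance conditional on the colours of all vertices other than $v$. For independent colours the best constant is $1$. Here each vertex may have about $\log n$ times as many neighbours as there are colours.

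\begin{corollary}\label{cor}
Whp the following holds for all $k$ as in Theorem \ref{main}a) and all $\epsilon\in(0,1)$.
\begin{enumerate}[a)]
\item From any initial colouring, the dynamics is within total variation distance $\epsilon$ of uniform after $2n(n\log k+\log(1/\epsilon))$ steps.
\item A randomised algorithm, running in time polynomial in $n$, $\log k$ and $1/\epsilon$, finds the number of $k$-colourings of $G$ to within a factor $1\pm\epsilon$ with probability at least $3/4$.
\end{enumerate}
\end{corollary}

\section{Outline}

The \emph{weight} of a family $\mc C$ of disjoint vertex sets is
\[
w(\mc C)=\sum_{C\in\mc C}q^{|C|}.
\]
If $\mc C$ consists of the classes of a colouring, this is roughly the number of colours available to a typical vertex. By convexity it is at least
\[
\lambda:=kq^{n/k}.
\]
In part a) of Theorem \ref{main} we have $\lambda\ge\log^{20}n$, and in part b) $\lambda$ is at most a small multiple of $1/\log n$.

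\subsubsection*{Frozen cores and the lower bound}

Part b) is a lower bound on the number of colours that the dynamics needs. A \emph{core} of a colouring is a non-empty set of vertices, each of which is adjacent to vertices of the core in all other colours. No vertex of a core can ever be recoloured. If we fix a partition of small weight and then choose the edges between its classes at random, a core is very likely to exist.

To transfer this to $G$, we take the \emph{first} partition of small weight, in a fixed order, whose classes are independent in $G$. The failure of all earlier partitions can only make edges more likely, and edges help to form a core. This is the same use of Harris's inequality as in the standard proof of Janson's inequality. It leaves us to show that some colouring of small weight exists, which we do for every relevant $k\ge\chi(G)$ by local improvements.

\subsubsection*{The Bochner identity and the upper bound}

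For part a), we expand $\|\mc Lf\|^2$, where $\mc L$ is the Laplacian of the graph of single-vertex recolourings. This is the Bochner method of Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. It has recently been applied to the hard-core model, where it brings in the smallest adjacency eigenvalue \cite{GJ}, and to colourings \cite{CL,Haq,Sch}. The expansion itself is not new. Its only possibly negative term comes from two adjacent vertices which could both move to the same colour $c$.

In a typical colouring, about $\lambda\log n$ vertices can move to $c$. They induce a subgraph whose smallest eigenvalue is of order $-\sqrt\lambda$ up to logarithmic factors, while the positive terms are of order $\lambda$. The difficulty is that we must deal with \emph{every} colouring. There are two kinds of obstruction, and we pay for both with the second differences in the expansion.
\begin{itemize}
\item A small colour class may admit far too many vertices. But then it can also grow in many ways, and we compare each colouring with those in which it has grown (Section \ref{conflicts}).
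\item A vertex $v$ may have very few available colours. To free a colour for $v$, we resample an entire colour class. Given suitable auxiliary data, this class follows a hard-core model, whose spectral gap we already control, and it avoids the neighbourhood of $v$ often enough (Sections \ref{hardcore} and \ref{short}). Hard-core models hidden in colourings are also used by Yang \cite{Yang}, for $k>\Delta$.
\end{itemize}

\section{Preliminaries and notation}

We assume throughout that $n$ is large. Logarithms without a base are natural, and implicit constants depend only on $p$. Let $V$ be the vertex set of $G$, and put
\[
N=\log_b n,\qquad \gamma=q/20 .
\]
We write $\Gamma(v)$ for the neighbourhood of $v$, and $F(S)$ for the set of vertices outside $S$ with no neighbour in $S$. Colour classes, and members of a family $\mc C$, may be empty. Let $r_{\mc C}(u)$ be the number of members of $\mc C$ which contain no neighbour of $u$. Finally, $M$ is the matrix with zero diagonal and $M_{uv}=\mathbf 1_{uv\in E(G)}-p$ for $u\ne v$, and $M[S]$ is its principal submatrix on $S$.

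\subsection{List of key facts}

With probability $1-O(n^{-2})$, the graph $G$ has the following properties. They are verified in the appendix.
\begin{enumerate}[(A)]
\item Every independent set has at most $3N$ vertices.
\item For every $S\subset V$, the operator norm of $M[S]$ is at most $6\sqrt{|S|\log n}$.
\item If $nq^{|S|}\ge\log^5n$, then $|F(S)|=(1\pm1/\log n)\,nq^{|S|}$.
\item For every non-empty family $\mc C$ of at most $2n$ disjoint vertex sets, all but at most $n\log^4n/w(\mc C)$ vertices $u$ satisfy
\[
|r_{\mc C}(u)-w(\mc C)|\le\frac{w(\mc C)}{10\log n}.
\]
\item Every set $W$ of at least $n^\gamma$ vertices contains an independent set of size $\lceil1.5\log_b|W|\rceil$.
\end{enumerate}

\subsection{Irreducibility}

The next lemma combines the recolouring argument of Bonamy and Bousquet \cite{BB} with a bound on the Grundy number of the kind first proved by McDiarmid \cite{McD}. Its proof is also in the appendix.

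\begin{lemma}\label{connected}
If (D) holds and $\lambda\ge\log^{20}n$, then the greedy algorithm uses fewer than $k$ colours on $G$, whatever the vertex order, and the Glauber dynamics on $k$-colourings is irreducible.
\end{lemma}

\section{Proof of the lower bound}

\subsection{Colourings of small weight}

In this subsection $G$ is any graph satisfying (A), (C) and (E).

\begin{lemma}\label{rebalance}
Let $k\le n/N$. Suppose that $V$ is partitioned into a set $W$ of size $m\ge n^{0.48}$ and $k-h$ independent sets of total weight $w_0$, where $m/h\le1.3\log_b m$. Then $V$ has a partition into $k$ independent sets of total weight at most
\[
w_0+b^2hq^{m/h}+5n^{-\gamma/2}.
\]
If $W=V$ and $h=k$, these sets can all be taken to have size at least $\gamma N$.
\end{lemma}

\begin{proof}
Let $m_1=\lceil m^{0.9}\rceil$. By (E), any set of $m_1$ vertices can be partitioned as follows: while $x\ge n^\gamma$ vertices remain, remove an independent set of size $\lceil1.5\log_b x\rceil$, and then split the rest into singletons. The number $h_1\le m_1$ of parts depends only on $m_1$. Apart from the singletons, the parts have size at least $1.5\gamma N$ and total weight at most $\sum_{x\ge n^\gamma}x^{-3/2}\le3n^{-\gamma/2}$.

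Before applying this procedure, we remove from $W$ exactly $h-h_1$ independent sets, of sizes as equal as possible, covering $m-m_1$ vertices. Their average size is $m/h+o(1)$, so each size lies within $2$ of $m/h$. Since $m/h+2\le1.5\log_b m_1$, (E) supplies these sets. Their total weight is at most $b^2hq^{m/h}$.

We now have $k$ independent sets, and it remains to enlarge the fewer than $n^\gamma$ singletons created above. Let $\{u\}$ be one of them. By (C), $u$ has at least $qn/2$ non-neighbours. At most $kqN/4\le qn/4$ of them lie in classes containing fewer than $qN/4$ of them. So by (A), at least $qn/(12N)$ classes contain at least $qN/4$ non-neighbours of $u$. Choose such a class for each singleton, all distinct, and move $\lceil qN/10\rceil$ non-neighbours of $u$ from it into $\{u\}$. Both resulting classes have size at least $qN/10=2\gamma N$. The classes altered in this step therefore have total weight at most $2n^{-\gamma}$.
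\end{proof}

\begin{lemma}\label{balanced}
For every $c>0$ there is a constant $C$ such that, whenever $k\ge\chi(G)$ and $n/k\ge N+C$, there is a partition of $V$ into $k$ independent sets, each of size at least $\gamma N/8$, with total weight at most $c/\log n$.
\end{lemma}

\begin{proof}
If $n/k\le1.3N$, then Lemma \ref{rebalance} with $W=V$ gives a partition of weight at most $b^2q^C/N+5n^{-\gamma/2}$, which suffices for large $C$.

So let $n/k>1.3N$, and take a partition into $k$ independent sets of minimum weight. Let $n_j$ be the number of classes of size $j$. It is enough to show that
\begin{equation}\label{profile}
n_jq^j\le n^{-\gamma/4}\quad\text{for all }j\le1.1N.
\end{equation}
Indeed, the total weight is then at most $(1.1N+1)n^{-\gamma/4}+n^{-0.1}\le n^{-\gamma/8}$, and this also forces every class to have size at least $\gamma N/8$.

Suppose that (\ref{profile}) fails for some $j$. We may assume that $n_j\ge n^{0.48}$. This is automatic if $j>N/2$. If $j\le N/2$, let $S$ be a class of size $j$. Moving a vertex into $S$ from a class of size at least $j+2$ would decrease the weight, so $F(S)$ is covered by classes of size at most $j+1$. By (C), some $j'\le j+1$ has $n_{j'}\ge nq^j/(2(j+1)^2)$. Then $n_{j'}\ge n^{0.48}$ and (\ref{profile}) fails for $j'$, so we replace $j$ by $j'$.

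The classes of size at least $1.2N$ cover at least $n/13$ vertices, so by (A) there are at least $k/30$ of them. Let $W$ be the union of $\lceil n_j/100\rceil$ of these classes and all classes of size $j$. If $W$ has $m$ vertices and consists of $h$ classes, then $m\ge n_j$, $h\le2n_j$ and
\[
j+N/2000\le m/h\le j+0.04N.
\]
Since (\ref{profile}) fails, $j\le\log_b m+0.02N$. As $\log_b m\ge0.48N$, it follows that $m/h\le1.3\log_b m$. Lemma \ref{rebalance} now replaces a contribution of at least $n_jq^j$ to the weight by at most
\[
2b^2n_jq^jn^{-1/2000}+5n^{-\gamma/2}<n_jq^j,
\]
contradicting minimality.
\end{proof}

\subsection{Frozen cores}

\begin{lemma}\label{core}
There is a constant $c>0$ with the following property. Let $\mc C$ be a partition of $V$ with class sizes in $[\gamma N/8,3N]$ and $w(\mc C)\le c/\log n$. Join vertices in different classes independently with probability $p$. Then the resulting colouring has a core with probability $1-O(n^{-2})$, uniformly in $\mc C$.
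\end{lemma}

\begin{proof}
Let $z=1/\log n$. For small enough $c$,
\begin{equation}\label{gen}
\sum_{C\in\mc C}(q+z)^{|C|}\le(1+bz)^{3N}w(\mc C)\le z/4 .
\end{equation}
A \emph{witness} consists of a set $S$, a non-empty \emph{root} $S_0=S\cap C_0$ with $C_0\in\mc C$, and a class $C(u)\not\ni u$ for each $u\in S$, subject to two conditions. First, $|C\setminus S|\ge\lfloor|C|/2\rfloor$ for every class $C$. Second, every vertex of $S$ can be reached from $S_0$ by steps which lead from a vertex $u$ to a vertex of $S\cap C(u)$. The witness \emph{occurs} if no $u\in S$ has a neighbour in $C(u)\setminus S$. The pairs of vertices involved are all distinct, so this has probability $\prod_{u\in S}q^{|C(u)\setminus S|}$.

\begin{claim*}
For $m\le\log^4n$, the expected number of occurring witnesses with a given root $S_0$ and $|S|=m$ is at most $z^{|S_0|}2^{-m}$.
\end{claim*}

To see this, we describe a witness in $m$ steps. Start with a list containing $S_0$, and declare $C_0$ to be seen. At each step, take the next vertex $u$ in the list and specify $C(u)$. If this class has not been seen, also specify $S\cap C(u)$ and append it to the list. Give the step the value $z^{a-1}q^{|C(u)\setminus S|}$, where $a$ vertices were appended. The probability of the witness is $z^{|S_0|}$ times the product of these values. At any step, the values of all possible choices sum to at most
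\[
z^{-1}\Big(\sum_{C\in\mc C}(q+z)^{|C|}+(m+1)q^{\gamma N/16-1}\Big)\le\frac12
\]
by (\ref{gen}), where the two terms correspond to unseen and seen classes. This proves the claim.

Now repeatedly delete a vertex $u$ for which some class $C(u)\not\ni u$ contains no undeleted neighbour of $u$. Call the neighbours of $u$ in $C(u)$ its \emph{parents}; they were all deleted before $u$. If the process ends before any class has lost half of its vertices, what remains is a core. Otherwise, stop it as soon as some class $C_0$ has lost $\lceil|C_0|/2\rceil$ vertices. The \emph{closure} of a set of deleted vertices consists of these vertices and all their ancestors. The closure of a non-empty set of deleted vertices from one class is an occurring witness, rooted in that class.

Consider the closure of all deleted vertices of $C_0$. If it has size at most $\log^4n$, we have such a witness with $|S_0|\ge\gamma N/16$. If not, some single vertex has a closure of size greater than $\log^2n$. The first such vertex to be deleted has at most $3N$ parents, so the size of its closure lies between $\log^2n$ and $\log^4n$. There are at most $n2^{3N}=n^{O(1)}$ possible roots. By the claim, the two cases together have probability at most
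\[
n^{O(1)}\big(z^{\gamma N/16}+2^{-\log^2n}\big)=O(n^{-2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}b)]
Take $c$ from Lemma \ref{core} and $C$ from Lemma \ref{balanced}. For each $k\le n$, fix an order on the partitions of $V$ into $k$ classes which satisfy the hypotheses of Lemma \ref{core}. Let $\Pi_k$ be the first of them whose classes are independent in $G$, if there is one. By Lemma \ref{balanced} and (A), whp $\Pi_k$ exists for all $k$ under consideration.

Fix one such partition $\mc C$, and condition on its classes being independent. The edges between classes remain independent. The event $\Pi_k=\mc C$ now says that every earlier partition has an edge inside some class, so it is increasing in these edges. The existence of a core for $\mc C$ is also increasing. By Harris's inequality \cite{Har}, increasing events are positively correlated, so
\[
\Pb(\mc C\text{ has no core}\mid\Pi_k=\mc C)=O(n^{-2}).
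\]
Averaging over $\mc C$ and summing over $k$, whp every $\Pi_k$ which exists has a core. Starting from $\Pi_k$, the dynamics never recolours a vertex of the core, and so it cannot reach a colouring obtained by permuting the colours cyclically.
\end{proof}

\section{Bounding the relaxation time}

From now on, $G$ is any graph satisfying (A)--(D).

\subsection{The Bochner identity}

We begin in a more general setting, because the same estimate will be used twice. Let $U\subset V$, give each vertex of $U$ an arbitrary finite set of permitted colours, and let $\Omega\neq\emptyset$ be the set of colourings of $G[U]$ by permitted colours. For $\sigma\in\Omega$, let $\ell_\sigma(v)$ be the number of permitted colours of $v$ which do not appear on its neighbours; this includes $\sigma(v)$.

A \emph{move} at $\sigma$ is a pair $m=(v,c)$, where $c\ne\sigma(v)$ is one of these colours. It leads to a colouring $\sigma^m$, and for $f:\Omega\to\R$ we write
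\[
\nabla_mf(\sigma)=f(\sigma^m)-f(\sigma),\qquad \mc Lf(\sigma)=-\sum_m\nabla_mf(\sigma).
\]
Two moves $(v,c)$ and $(u,c')$ at $\sigma$ with $u\ne v$ \emph{conflict} if $c=c'$ and $uv$ is an edge. Otherwise they are \emph{compatible}, and can be made one after the other in either order. Define
\begin{gather*}
\mc E(f)=\sum_\sigma\sum_m(\nabla_mf(\sigma))^2,\qquad
\mc S(f)=\sum_\sigma\sum_{m=(v,c)}\ell_\sigma(v)(\nabla_mf(\sigma))^2,\\
\mc H(f)=\sum_\sigma\ \sum_{m,m'\text{ compatible}}(\nabla_{m'}\nabla_mf(\sigma))^2 .
\end{gather*}
Pairs of moves are always ordered, and norms are taken with respect to counting measure.

\begin{lemma}\label{bochner}
For every $f$,
\[
\|\mc Lf\|^2=\frac12\mc S(f)+\frac14\mc H(f)+\sum_\sigma\ \sum_{m,m'\text{ conflicting}}\nabla_mf(\sigma)\nabla_{m'}f(\sigma).
\]
\end{lemma}

\begin{proof}
Expand $\|\mc Lf\|^2$ as the sum of $\nabla_mf(\sigma)\nabla_{m'}f(\sigma)$ over all triples $(\sigma,m,m')$. First consider pairs of moves at the same vertex $v$. Fix the colours of all other vertices, and let $f_1,\dots,f_\ell$ be the values of $f$ on the $\ell$ extensions to $v$. These contribute
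\[
\sum_a\Big(\sum_c(f_c-f_a)\Big)^2=\frac\ell2\sum_{a,c}(f_c-f_a)^2,
\]
which sums to $\mc S(f)/2$. Two compatible moves generate a square of four colourings, with values $f_{00},f_{01},f_{10},f_{11}$, say. Each square arises from eight triples. Together they contribute $2(f_{00}-f_{01}-f_{10}+f_{11})^2$, and these terms sum to $\mc H(f)/4$.
\end{proof}

\subsection{Contribution from conflicting moves}\label{conflicts}

Given $\sigma$ and a colour $c$, let $X$ be the set of vertices $v$ for which $(v,c)$ is a move at $\sigma$. For $v\in X$, let
\[
D_{\sigma,c}(v)=\big|\{u\in X\setminus\{v\}: u\notin\Gamma(v),\ \ell_\sigma(u)\le\ell_\sigma(v)\}\big|.
\]

\begin{lemma}\label{form}
For every $x\in\R^X$,
\[
\sum_{\substack{u,v\in X\\ uv\in E(G)}}x_ux_v\ge-\sum_{v\in X}O\Big(\log^6n+\frac{D_{\sigma,c}(v)}{\log^3n}\Big)x_v^2,
\]
where the sum on the left is over ordered pairs.
\end{lemma}

\begin{proof}
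Write $D=D_{\sigma,c}$. Suppose that exactly $y\ge1$ vertices of $X$ have $D(v)\le d$. Each non-adjacent pair among them is counted by $D$ at one of its ends, so there are at most $dy$ such pairs. Applying (B) to the all-ones vector on these vertices gives $q(y-1)\le2d+6\sqrt{y\log n}$. Hence $y=O(d+\log n)$.

List $X$ in increasing order of $D$. Let $X_j$ be the set of vertices with positions in $[2^j,2^{j+1})$, and let $x_j$ be the restriction of $x$ to $X_j$. By the previous paragraph,
\begin{equation}\label{position}
2^j=O(D(v)+\log n)\quad\text{for all }v\in X_j .
\end{equation}
For $i\le j$, (B) applied to $X_i\cup X_j$ yields
\[
2|x_i^TMx_j|\le12\sqrt{2^{j+1}\log n}\,\|x_i\|\|x_j\|\le\log^5n\,\|x_i\|^2+\frac{72\cdot2^j}{\log^4n}\|x_j\|^2 .
\]
There are $O(\log n)$ blocks, so $|x^TMx|\le\sum_jO(\log^6n+2^j/\log^3n)\|x_j\|^2$. The sum in the lemma equals $p(\sum_vx_v)^2-p\|x\|^2+x^TMx$, and the result follows from (\ref{position}).
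\end{proof}

\begin{lemma}\label{growth}
For every $f$,
\[
\sum_\sigma\sum_{m=(v,c)}D_{\sigma,c}(v)(\nabla_mf(\sigma))^2\le2\mc H(f)+6N\mc S(f).
\]
\end{lemma}

\begin{proof}
Let $u$ be counted by $D_{\sigma,c}(v)$. Then $m'=(u,c)$ is compatible with $m=(v,c)$, and with $\sigma'=\sigma^{m'}$ we have
\[
(\nabla_mf(\sigma))^2\le2(\nabla_{m'}\nabla_mf(\sigma))^2+2(\nabla_mf(\sigma'))^2 .
\]
The first terms sum to at most $2\mc H(f)$. For the second terms, fix $\sigma'$ and $m$. The vertex $u$ has colour $c$ in $\sigma'$, so by (A) there are at most $3N$ choices for it. Since $u$ and $v$ are not adjacent, the number of choices for its colour in $\sigma$ is at most $\ell_{\sigma'}(u)=\ell_\sigma(u)\le\ell_\sigma(v)=\ell_{\sigma'}(v)$.
\end{proof}

We can now give a criterion for (\ref{ES}). The last step of its proof is H\"ormander's duality argument, familiar from the Brascamp--Lieb variance inequality.

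\begin{lemma}\label{criterion}
Suppose that $\Omega$ is connected under moves, and that for all $f$,
\begin{equation}\label{hardy}
\mc E(f)\le\frac{\mc S(f)+\mc H(f)}{\log^8n}.
\end{equation}
Then the uniform distribution on $\Omega$ satisfies (\ref{ES}).
\end{lemma}

\begin{proof}
Apply Lemma \ref{form} for each $\sigma$ and $c$, with $x_v=\nabla_{(v,c)}f(\sigma)$. By Lemmas \ref{bochner} and \ref{growth} and then (\ref{hardy}),
\[
\|\mc Lf\|^2\ge\Big(\frac12-O(\log^{-2}n)\Big)\mc S(f)+\frac18\mc H(f)-O(\log^6n)\mc E(f)
\ge\Big(\frac12-O(\log^{-2}n)\Big)\mc S(f).
\]
Next, fixing the colours outside each vertex $v$ in turn shows that
\begin{equation}\label{dirichlet}
Q(h):=\frac12\sum_\sigma\sum_{m=(v,c)}\frac{(\nabla_mh(\sigma))^2}{\ell_\sigma(v)}=|\Omega|\sum_v\E\Var_vh .
\end{equation}
We may assume that $h$ has mean zero. As $\Omega$ is connected, $h=\mc Lf$ for some $f$, and so $\|h\|^2=\frac12\sum_\sigma\sum_m\nabla_mh(\sigma)\nabla_mf(\sigma)$. By the Cauchy--Schwarz inequality,
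\[
\|h\|^4\le Q(h)\cdot\tfrac12\mc S(f)\le\big(1+O(\log^{-2}n)\big)Q(h)\|h\|^2 .\qedhere
\]
\end{proof}

\subsection{Resampling one colour class}\label{hardcore}

For $X\subset V$ and $t>0$, the \emph{hard-core measure} $\mu_{X,t}$ gives each independent set $I\subset X$ the probability $t^{-|I|}/Z_t(X)$, where $Z_t(X)$ is the normalising constant.

\begin{lemma}\label{hcgap}
Let $X\subset V$, and let $t\ge\log^8n$ be an integer. For $I\sim\mu_{X,t}$ and any function $\varphi$,
\[
\Var\varphi(I)\le2\,\E\sum_{u\in I}\big(\varphi(I)-\varphi(I\setminus\{u\})\big)^2 .
\]
\end{lemma}

\begin{proof}
Permit each vertex of $X$ one common colour and $t$ colours which no other vertex may use. In a uniformly random colouring, the class $I$ of the common colour has distribution $\mu_{X,t}$. The set of colourings is connected, and (\ref{hardy}) holds because $\ell_\sigma(v)\ge t$ always. Apply Lemma \ref{criterion} to $h=\varphi(I)$. By (\ref{dirichlet}), $\sum_v\E\Var_vh$ is $t/(t+1)$ times the expectation on the right-hand side above.
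\end{proof}

\begin{lemma}\label{avoid}
Let $v\in V$, let $X\subset V\setminus\{v\}$ have size at least $n-n/\log^2n$, and let $\log^8n\le t\le2n$. Then $I\sim\mu_{X,t}$ is disjoint from $\Gamma(v)$ with probability $\Omega(t/n)$.
\end{lemma}

\begin{proof}
Let $d$ be the largest integer with $nq^d\ge\log^5n$, and put $a_j=\prod_{i=0}^{j-1}nq^i$. By (C), for $i\le j\le d+1$ every independent $i$-set can be extended to an independent $j$-set by $\Theta(a_j/a_i)$ ordered sequences of vertices. In particular, the number $s_j$ of independent $j$-sets in $G$ is $\Theta(a_j/j!)$.

Let $0\le j\le d$. The number of independent $(j+1)$-sets containing $v$ is $\Theta(a_{j+1}/(n\,j!))$. Only a fraction $O(j/n)$ of them contain any given further vertex, so only a fraction $o(1)$ contain a vertex outside $X\cup\{v\}$. Removing $v$, we find $\Omega(s_{j+1}/n)$ independent $j$-sets in $X\setminus\Gamma(v)$.

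For $j>d$, (C) gives $s_{j+1}\le2nq^ds_j\le ts_j/2$. Therefore
\[
Z_t(X\setminus\Gamma(v))\ge\Omega(t/n)\sum_{j=1}^{d+1}s_jt^{-j}\ge\Omega(t/n)\big(Z_t(V)-1\big).
\]
Since $Z_t(V)\ge1+n/t\ge3/2$ and $Z_t(V)\ge Z_t(X)$, the right-hand side is $\Omega(t/n)Z_t(X)$.
\end{proof}

\subsection{Vertices with few available colours}\label{short}

We return to ordinary $k$-colourings. Fix a vertex $v$ and a set $K$ of at most two colours. Let $\Omega_{v,K}$ be the set of $k$-colourings of $G-v$ in which no colour from $K$ appears on $\Gamma(v)$. For $\tau\in\Omega_{v,K}$, let $\ell(\tau)$ be the number of colours absent from $\Gamma(v)$. For $g:\Omega_{v,K}\to\R$, let $\mc D(g)$ be the sum of $(g(\tau)-g(\tau'))^2$ over all unordered pairs $\tau,\tau'\in\Omega_{v,K}$ which differ at exactly one vertex.

\begin{lemma}\label{lists}
If $k\le2n$ and $\lambda\ge\log^{20}n$, then for every $g$,
\[
\sum_\tau g(\tau)^2\le\frac1{\log^8n}\Big(\mc D(g)+\sum_\tau\ell(\tau)g(\tau)^2\Big).
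\]
\end{lemma}

\begin{proof}
The hypotheses imply that $n/k=O(\log n)$. Let $\eta=1/\log n$. Fix a set $J$ of $\lceil k/\log^4n\rceil$ colours outside $K$, and let $R$ consist of the colours outside $J\cup K$. For a colouring $\tau$ and a vertex $u\neq v$, let $r_\tau(u)$ be the number of colours in $R$ which do not appear on the neighbours of $u$. We call $u$ \emph{$t$-typical} in $\tau$ if
\[
t\le r_\tau(u)\le(1+\eta)t .
\]
By rounding a geometric progression, we can choose a set $\mc T$ of $O(\log^2n)$ integers in $[\lambda/4,k]$ which meets $[(1-\eta/2)w,(1-\eta/4)w]$ for every $w\in[\lambda/2,k]$.

\medskip\noindent\emph{An auxiliary chain.}
For $j\in J$ and $t\in\mc T$, a \emph{base} is a colouring $\rho\in\Omega_{v,K}$ which does not use the colour $j$. Let $X(\rho,t)$ be the set of vertices which are $t$-typical in $\rho$ and have a colour in $R$. For an independent set $I\subset X(\rho,t)$, let $\rho^I\in\Omega_{v,K}$ be obtained by giving $I$ the colour $j$. Define symmetric rates
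\[
\kappa(\tau,\tau')=\sum_{j,t,\rho}\ \sum_{\substack{I,I':\\ \rho^I=\tau,\ \rho^{I'}=\tau'}}\frac{t^{-|I|}\,t^{-|I'|}}{Z_t(X(\rho,t))}.
\]
In words, from $\tau=\rho^I$ we resample the class of colour $j$ from $\mu_{X(\rho,t),t}$, at rate $t^{-|I|}$.

Given $\tau$, $j$ and $t$, let $I=\tau^{-1}(j)$. To obtain a base from $\tau$, each $u\in I$ must choose one of its $r_\tau(u)$ available colours in $R$. Since $I$ is independent, these choices do not interact, and $r_\rho(u)=r_\tau(u)$ for $u\in I$. So there is no base with $\rho^I=\tau$ unless all vertices of $I$ are $t$-typical in $\tau$. If they are, then by (A),
\begin{equation}\label{bases}
1\le\sum_{\rho:\,\rho^I=\tau}t^{-|I|}=\prod_{u\in I}\frac{r_\tau(u)}t\le(1+\eta)^{3N}=O(1).
\end{equation}
We will bound the Dirichlet form
\[
\mc F(g)=\frac12\sum_{\tau,\tau'}\kappa(\tau,\tau')(g(\tau)-g(\tau'))^2
=\sum_{j,t,\rho}Z_t(X(\rho,t))\,\Var_{I\sim\mu_{X(\rho,t),t}}g(\rho^I)
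\]
from above and from below.

\medskip\noindent\emph{The upper bound.}
By Lemma \ref{hcgap},
\[
\mc F(g)\le2\sum_{j,t,\rho}\sum_It^{-|I|}\sum_{u\in I}\big(g(\rho^I)-g(\rho^{I\setminus\{u\}})\big)^2 .
\]
The two colourings in each term differ only at $u$, where one has the colour $j\in J$ and the other has the colour $\rho(u)\in R$. Such a pair determines $j$, $u$, $I$ and $\rho(u)$. Hence, as in (\ref{bases}), its total coefficient for each $t$ is $O(1/t)$. It follows that
\begin{equation}\label{upper}
\mc F(g)\le O(|\mc T|/\lambda)\,\mc D(g)\le\mc D(g).
\end{equation}

\medskip\noindent\emph{The lower bound.}
Let $x(\tau)\le\ell(\tau)$ be the number of colours in $J$ which are absent from $\Gamma(v)$. Resampling the class of $j$ leaves all other classes in $J$ unchanged, so it changes $x$ by at most $1$. It can decrease $x$ only if $j$ is absent from $\Gamma(v)$. By (\ref{bases}), $x$ therefore decreases at total rate $O(x(\tau)\log^2n)$.

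To bound the rate at which $x$ increases, let $w$ be the weight of the classes of $\tau$ with colours in $R$. As $|R|=(1-O(\log^{-4}n))k$, convexity gives
\[
k\ge w\ge|R|q^{n/|R|}\ge\lambda/2 .
\]
Choose $t\in\mc T$ with $(1-\eta/2)w\le t\le(1-\eta/4)w$. By (D), all vertices $u$ outside a set $B$ of size at most $2n/\log^{16}n\le|J|/2$ satisfy $|r_\tau(u)-w|\le\eta w/10$, and hence
\begin{equation}\label{robust}
t+3N\le r_\tau(u)\le(1+\eta)t .
\end{equation}
At least $|J|/2-x(\tau)$ colours $j\in J$ have a class $I$ which meets $\Gamma(v)$ and misses $B$. For each of them, (\ref{bases}) applies. In any base $\rho$ with $\rho^I=\tau$ we have $r_\tau(u)-3N\le r_\rho(u)\le r_\tau(u)$ for all $u$. So by (\ref{robust}), $X(\rho,t)$ contains every vertex outside $B$ whose colour in $\tau$ lies in $R$. Thus
\[
|X(\rho,t)|\ge n-1-|B|-3N(|J|+2)\ge n-n/\log^2n .
\]
By Lemma \ref{avoid}, each such colour $j$ disappears from $\Gamma(v)$ at rate $\Omega(t/n)$.

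Put $W(\tau)=2^{-x(\tau)}$. An increase in $x$ halves $W$, and a decrease doubles it. Since $\lambda/4\le t\le2n$ and $|J|=\Omega(n/\log^5n)$, we obtain
\[
\sum_{\tau'}\kappa(\tau,\tau')\Big(1-\frac{W(\tau')}{W(\tau)}\Big)\ge\Omega\Big(\frac\lambda{\log^5n}\Big)-O(\log^2n)\,\ell(\tau).
\]
Using the symmetry of $\kappa$ and the inequality
\[
2g(\tau)g(\tau')\le g(\tau)^2\frac{W(\tau')}{W(\tau)}+g(\tau')^2\frac{W(\tau)}{W(\tau')},
\]
we conclude that
\[
\mc F(g)\ge\Omega\Big(\frac\lambda{\log^5n}\Big)\sum_\tau g(\tau)^2-O(\log^2n)\sum_\tau\ell(\tau)g(\tau)^2 .
\]
Together with (\ref{upper}) and $\lambda\ge\log^{20}n$, this proves the lemma.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{main}a)]
The assumption on $k$ gives $\lambda\ge\log^{22}n/N\ge\log^{20}n$. We use only this inequality and (A)--(D). Let $\Omega$ be the set of all $k$-colourings of $G$, which is non-empty and connected by Lemma \ref{connected}.

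We verify (\ref{hardy}). If $k>2n$, it holds because $\ell_\sigma(v)\ge n$ always. Suppose that $k\le2n$. A colouring $\sigma$ together with a move $(v,c)$ is the same as a vertex $v$, two distinct colours $a=\sigma(v)$ and $c$, and a colouring $\tau\in\Omega_{v,\{a,c\}}$. Let $g_{v,a,c}(\tau)=\nabla_{(v,c)}f(\sigma)$. The moves compatible with $(v,c)$ are precisely the single-vertex changes of $\tau$ within $\Omega_{v,\{a,c\}}$. Therefore
\[
\mc E(f)=\sum_{v,a,c}\sum_\tau g_{v,a,c}(\tau)^2,\qquad
\mc S(f)=\sum_{v,a,c}\sum_\tau\ell(\tau)g_{v,a,c}(\tau)^2,\qquad
\mc H(f)=2\sum_{v,a,c}\mc D(g_{v,a,c}),
\]
and (\ref{hardy}) follows by summing Lemma \ref{lists}. So (\ref{ES}) holds by Lemma \ref{criterion}.

The transition operator is the average of $n$ orthogonal projections, one for each vertex. It is positive semidefinite, and
\[
\trel=\max_h\frac{n\Var h}{\sum_v\E\Var_vh},
\]
where $h$ ranges over non-constant functions. The upper bound on $\trel$ is therefore (\ref{ES}). For the lower bound, let $h$ indicate that a fixed vertex has a fixed colour. Then only one term in the denominator is non-zero, and it is at most $\Var h$.
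\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part a) follows from $|\Omega|\le k^n$ and the standard bound $\lceil\trel\log(|\Omega|/\epsilon)\rceil$ on the mixing time \cite[Theorem 12.4]{LP}.

For part b) we use the usual reduction from counting to sampling \cite{JVV}. Let $G_i$ be the subgraph induced by the first $i$ vertices, and let $P_i$ be its number of $k$-colourings. By a union bound, whp $G_i$ satisfies (A)--(D), with $i$ in place of $n$, for all $n^{0.4}\le i\le n$. Also $kq^{i/k}\ge\lambda\ge\log^{20}i$. So we can sample colourings of these graphs by running the dynamics from a greedy colouring.

Let $i_0=\min(n,\lfloor\sqrt k\rfloor)\ge n^{0.4}$. A random assignment of colours to $G_{i_0}$ is proper with probability at least $1/2$, so $P_{i_0}$ can be estimated directly. For $i_0<i\le n$, the ratio $P_i/P_{i-1}$ is the mean number of colours available to vertex $i$ in a uniformly random colouring of $G_{i-1}$. This number is at most $k<n^2$. Its mean is at least $1$: this is clear if $k>2i$, and otherwise follows from Lemma \ref{lists} for $G_i$ with $K=\emptyset$ and $g\equiv1$. Hence polynomially many samples give $P_{i_0}$ and all the ratios to within a factor $1\pm\epsilon/(4n)$, with probability at least $3/4$. Their product is the required estimate.
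\end{proof}

\section{Outlook}

Theorem \ref{main} leaves a window of width $O(\log\log n)$ in the rate $n/k$, and we have not tried to optimise the constant $22$. A first moment calculation suggests that colourings in which no vertex can move appear at $n/k=\log_bn-2\log_b\log n+O(1)$, and we expect this to be the true threshold. It would be interesting to determine it up to $o(1)$, as has been done for the chromatic number.

Although the relaxation time is asymptotically exact, our bound on the mixing time is only $O(n^2\log n)$ for polynomially bounded $k$. We conjecture that for $k\ge(1+\epsilon)n/\log_bn$ the mixing time is $(1+o(1))n\log n$. Finally, part b) concerns single-vertex dynamics and is not a lower bound for general algorithms. Karp's problem remains open.

\appendix
\section{Appendix}

\subsubsection*{Proof of Facts (A)--(E).}

(A) For $s=\lceil3N\rceil$, the expected number of independent $s$-sets is at most $n^sq^{\binom s2}=n^{-\Omega(\log n)}$.

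\medskip\noindent
(B) Fix a set $S$ of size $s\ge1$ and a unit vector $x\in\R^S$. By Hoeffding's inequality, $\Pb(|x^TMx|>y)\le2e^{-y^2}$. The unit sphere of $\R^S$ has a $1/4$-net of size at most $9^s$, and $\|M[S]\|$ is at most twice the maximum of $|x^TMx|$ over this net. With $y=3\sqrt{s\log n}$, the probability that (B) fails is at most $\sum_{s\ge1}2(9n)^sn^{-9s}=O(n^{-8})$.

\medskip\noindent
(C) The size of $F(S)$ is binomial with mean $(n-|S|)q^{|S|}$. By Chernoff's bound, (C) fails for a given $S$ with probability $\exp(-\Omega(\log^3n))$. There are $\exp(O(\log^2n))$ sets to consider.

\medskip\noindent
(D) Fix $\mc C$ and write $w=w(\mc C)$. We may assume that $w\ge\log^4n$, since otherwise the statement is vacuous. For each $u$, $r_{\mc C}(u)$ is a sum of independent indicators with mean in $[w,w+1]$. So the event $B_u$ that $u$ violates the inequality has probability $\exp(-\Omega(w/\log^2n))$. Each possible edge affects only the events $B_u$ of its two ends. In this situation, Finner's inequality \cite{Fin} states that
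\[
\Pb\Big(\bigcap_{u\in S}B_u\Big)\le\prod_{u\in S}\Pb(B_u)^{1/2}.
\]
For $|S|>n\log^4n/w$, this is $\exp(-\Omega(n\log^2n))$. There are only $\exp(O(n\log n))$ choices for $\mc C$ and $S$.

\medskip\noindent
(E) For large $m$, the probability that $\mc G(m,p)$ has no independent set of size $\lceil1.5\log_bm\rceil$ is at most $\exp(-m^{3/2})$. This is a weak form of the estimate behind Bollob\'as' theorem; see \cite[Chapter 7]{JLR}. Now sum over the at most $n^m$ sets of each size $m\ge n^\gamma$. \qed

\subsubsection*{Proof of Lemma \ref{connected}.}

Call a colouring \emph{greedy} if every vertex has a neighbour of each smaller colour. Suppose that $G$ has a greedy colouring with at least $k$ colours, so that $k\le n$ and $n/k=O(\log n)$. Let $\mc C$ consist of its first $h=k-\lceil k/\log^4n\rceil$ classes. By convexity, $w(\mc C)\ge hq^{n/h}\ge\lambda/2$. The later classes contain at least $k/\log^4n=\Omega(n/\log^5n)$ vertices $u$, and each has $r_{\mc C}(u)=0$. But (D) allows at most $2n/\log^{16}n$ such vertices, a contradiction.

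It remains to show that if all greedy colourings of a graph $H$ use fewer than $k$ colours, then its $k$-colourings are connected under moves. We use induction on $k$; there is nothing to prove if $H$ has no vertices. Fix a maximal independent set $I$. From any $k$-colouring, lower the colours of single vertices for as long as possible. The result is greedy, so it does not use the colour $k$, and we can move the vertices of $I$ to that colour one at a time. Any greedy colouring of $H-I$ extends to a greedy colouring of $H$ with $I$ as a new first class, and so uses fewer than $k-1$ colours. By induction, the $(k-1)$-colourings of $H-I$ are connected. \qed

\end{document}
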